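\documentclass[journal,twocolumn]{IEEEtran}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RE}{\mathcal{R}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title{Finiteness and Uniqueness of Point Vortex Crystals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that for every $n$, a system of $n$ point vortices in the plane has finitely many relative equilibria unless its circulations lie in an explicit algebraic set of codimension two, and that for $n \le 6$ no positive circulations are exceptional. Both statements go beyond the previous limit of five vortices. We also count the complex relative equilibria with multiplicity. For generic circulations their number is a sum over pairs of set partitions, equal to $5$, $56$, $1104$, $33384$ for $n=3,4,5,6$. In addition, we prove that for almost all positive circulations the energy determines a relative equilibrium up to congruence, so that the configuration of least energy is unique.
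\end{abstract}

\section{Introduction}

A vortex crystal, or relative equilibrium, is an arrangement of point vortices that rotates rigidly. Such arrangements model patterns in rotating superfluids, magnetized electron columns, and geophysical flows; see \cite{Aref,Newton}. Vortices with real circulations $\Gamma_1,\dots,\Gamma_n$ at distinct points $z_1,\dots,z_n\in\CC$ move according to
\begin{equation}\label{eq:motion}
\frac{d\bar z_i}{dt}=\frac{1}{2\pi\sqrt{-1}}\sum\nolimits_{j\ne i}\frac{\Gamma_j}{z_i-z_j},
\end{equation}
and they rotate rigidly about a point $c$ precisely when
\begin{equation}\label{eq:re}
\lambda(\bar z_i-\bar c)=\sum\nolimits_{j\ne i}\frac{\Gamma_j}{z_i-z_j},\qquad i=1,\dots,n,
\end{equation}
for some real $\lambda\neq0$. The \textit{finiteness problem} asks whether \eqref{eq:re} has finitely many solutions up to similarity. It is the vortex counterpart of Smale's sixth problem \cite{Smale}. Some restriction on the circulations is necessary (Example~\ref{ex:roberts}), so one asks the question for generic circulations and for positive ones. To our knowledge, both versions have been answered only for $n\le5$.

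Our uniqueness result uses an idea from tensor approximation. Qi, Comon, and Lim \cite{QCL}, building on Friedland and Ottaviani \cite{FO}, prove that best approximations are generically unique by regarding the optimal value as a function of the data. All optimizers share this function, and its derivative identifies the optimizer. We take the circulations as the data and the energy as the value. The derivative now involves logarithms of the mutual distances, and these can be separated from the algebraic terms.

After fixing notation in Section~\ref{sec:defn} and reviewing earlier work in Section~\ref{sec:known}, we prove finiteness for almost all circulations in Section~\ref{sec:unique} and then use this idea to show that, for almost all positive circulations, the energy separates noncongruent relative equilibria (Theorem~\ref{thm:unique}). The finiteness argument does not confine the exceptions to an explicit algebraic set. In Section~\ref{sec:resonance} we therefore split its basic identity into one identity for each length scale. From this we deduce in Section~\ref{sec:finite} that finiteness holds outside an explicit set of codimension two for every $n$ (Theorem~\ref{thm:codim}), and for all positive circulations when $n\le6$ (Theorem~\ref{thm:six}). In Section~\ref{sec:count} the same identities give the exact number of complex solutions (Theorem~\ref{thm:count}).

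Two questions are left open. We do not prove finiteness for \textit{all} positive circulations when $n\ge7$, and our count is with multiplicity: we do not prove that all multiplicities are generically one.

\section{Point vortices}\label{sec:defn}

Throughout, $n\ge2$, $[n]=\{1,\dots,n\}$, and all circulations are nonzero. They may be complex unless we say otherwise. We write $z_{ij}=z_i-z_j$ and
\[
\Gamma_A=\sum_{i\in A}\Gamma_i,\quad L=\sum_{i<j}\Gamma_i\Gamma_j,\quad \langle z,w\rangle=\sum_{i}\Gamma_iz_iw_i .
\]
Note that $\langle\cdot,\cdot\rangle$ is bilinear and not Hermitian.

\begin{defi}
For real $\Gamma$, a \textit{relative equilibrium} is a solution of \eqref{eq:re} with distinct $z_i$. It is \textit{normalized} if $c=0$ and $\lambda=\pm1$.
\end{defi}

Every relative equilibrium can be normalized by a translation and a dilation. As in \cite{AK,ON07}, we make the equations algebraic by treating $\lambda\bar z$ as a second unknown.

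\begin{defi}\label{def:complex}
A \textit{complex relative equilibrium} is a pair $(z,w)\in\CC^n\times\CC^n$ with $z_{ij}w_{ij}\ne0$ for all $i\ne j$ and
\begin{equation}\label{eq:zw}
w_i=\sum\nolimits_{j\ne i}\frac{\Gamma_j}{z_{ij}},\qquad z_i=\sum\nolimits_{j\ne i}\frac{\Gamma_j}{w_{ij}}
\end{equation}
for all $i$. We identify $(z,w)$ with $(az,a^{-1}w)$ for $a\in\CC^*$ and denote the set of classes by $\RE(\Gamma)$.
\end{defi}

A normalized relative equilibrium $z$ gives the solution $(z,\lambda\bar z)$, and two of them give the same class only if they differ by a rotation. So any bound on the size of $\RE(\Gamma)$ bounds the number of relative equilibria up to translation, rotation, and dilation. Every solution of \eqref{eq:zw} satisfies
\begin{equation}\label{eq:basic}
\sum\nolimits_i\Gamma_iz_i=\sum\nolimits_i\Gamma_iw_i=0,\qquad\langle z,w\rangle=L .
\end{equation}
In particular $\lambda=1$ when the circulations are positive.

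Choosing representatives with $z_{12}=1$ makes $\RE(\Gamma)$ a quasi-affine algebraic set. If it is infinite, it contains an irreducible curve. We call the smooth projective model $X$ of such a curve a \textit{curve of relative equilibria}. The $z_i$ and $w_i$ are then rational functions on $X$, and by \eqref{eq:zw} the differences $z_{ij},w_{ij}$ are not all constant.

\section{Finiteness for few vortices}\label{sec:known}

The classical case is $n=3$, where a relative equilibrium is collinear or equilateral. The following three results mark the progress since then.

\begin{theorem}[O'Neil \cite{ON87}]
For every $n$ and generic circulations, there are at most $n!/2$ collinear relative equilibria.
\end{theorem}

\begin{theorem}[O'Neil \cite{ON07}, Hampton--Moeckel \cite{HM09}]
Four vortices with generic circulations have finitely many relative equilibria.
\end{theorem}

\begin{theorem}[Yu--Zhu \cite{YZ}]\label{thm:YZ}
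Five vortices have finitely many relative equilibria if their circulations lie outside a subvariety of codimension two, and also if their circulations have the same sign.
\end{theorem}

For four vortices O'Neil obtained the generic bound $56$, and Yu \cite{Yu} later treated special circulations. For six vortices, Dias and Pan \cite{DP} proved generic finiteness within a symmetric class. The gravitational problem has followed a parallel course \cite{HM06,AK,JL}, and its five-body case was recently completed for all positive masses \cite{Tomar,CT,LL}.

Theorem~\ref{thm:YZ} rests on the method of Albouy and Kaloshin \cite{AK}, who list all the ways in which a family of complex solutions can degenerate and then play the cases off against each other. The list grows rapidly with $n$. We borrow from \cite{AK} the principle that a nonconstant function on such a family must have both zeros and poles. In place of the list we use an identity that holds for every $n$.

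\section{Existence and generic uniqueness of ground states}\label{sec:unique}

For positive circulations, define the \textit{energy} $H$ and the function $\Phi$ by
\[
H=-\sum_{i<j}\Gamma_i\Gamma_j\log\lvert z_{ij}\rvert,\qquad
\Phi=\sum_i\Gamma_i\lvert z_i\rvert^2+2H .
\]
The critical points of $\Phi(\Gamma,\cdot)$ are the normalized relative equilibria, and $\Phi=L+2H$ at each of them by \eqref{eq:basic}. A \textit{ground state} is a minimizer of $H$ subject to $\sum_i\Gamma_i\lvert z_i\rvert^2=L$.

\begin{lemma}[Existence]\label{lem:exist}
For positive circulations a ground state exists, and every ground state is a normalized relative equilibrium.
\end{lemma}

\begin{proof}
The function $\Phi$ tends to $+\infty$ at collisions and at infinity, so it attains its minimum. On each ray $\{\tau z:\tau>0\}$ it is minimal exactly where $\sum_i\Gamma_i\lvert \tau z_i\rvert^2=L$. Hence the ground states are the minimizers of $\Phi$.
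\end{proof}

We first use the fact that all members of a connected family of critical points share one critical value.

\begin{proposition}\label{prop:soft}
If the products $\Gamma_i\Gamma_j$, $i<j$, are linearly independent over $\mathbb{Q}$, then $\RE(\Gamma)$ is finite.
\end{proposition}

\begin{proof}
Suppose that $X$ is a curve of relative equilibria, and let $s_{ij}=z_{ij}w_{ij}$. By \eqref{eq:zw} and \eqref{eq:basic},
\[
\sum_{i<j}\Gamma_i\Gamma_j\frac{ds_{ij}}{s_{ij}}=\langle dz,w\rangle+\langle z,dw\rangle=0 .
\]
Taking residues at any point of $X$ gives
\begin{equation}\label{eq:residue}
\sum\nolimits_{i<j}\Gamma_i\Gamma_j\ord s_{ij}=0 .
\end{equation}
By hypothesis, no $s_{ij}$ has a zero or a pole, so all are nonzero constants. Since $z_{12}=1$, we have $w_{12}=s_{12}$, and for $k\ge3$,
\[
(z_{1k}-1)(s_{1k}/z_{1k}-s_{12})=s_{2k}.
\]
This is a nontrivial quadratic equation for $z_{1k}$ with constant coefficients. So all $z_{ij}$ and $w_{ij}$ are constant, a contradiction.
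\end{proof}

Next we differentiate the critical value with respect to the data, as in the generic uniqueness proof of \cite[Section~IV]{QCL}. The facts we need about Nash functions are collected in the Appendix.

\begin{theorem}\label{thm:unique}
There is a closed set of measure zero in $(0,\infty)^n$ such that, for $\Gamma$ outside it, any two normalized relative equilibria with the same energy differ by a rotation or a reflection.
\end{theorem}

\begin{proof}
The pairs $(\Gamma,z)$, where $\Gamma$ is positive and $z$ is a normalized relative equilibrium with $z_{12}>0$, form a semialgebraic set. Its fiber over almost every $\Gamma$ is finite by Proposition~\ref{prop:soft}. Hence, up to a closed null set, the orthant is a finite union of disjoint connected open sets $U$, over each of which the solutions are given by finitely many Nash maps.

Let $z(\Gamma)$ and $z'(\Gamma)$ be two such maps on $U$. The difference of their energies is real analytic, so either its zero set is null or it vanishes identically. It suffices to show that in the second case
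\[
f_{ij}:=\lvert z_{ij}\rvert^2/\lvert z'_{ij}\rvert^2=1\quad\text{for all } i\ne j .
\]
In that case $\Phi(\Gamma,z(\Gamma))=\Phi(\Gamma,z'(\Gamma))$ on $U$. Since $z(\Gamma)$ is a critical point,
\[
\frac{\partial}{\partial\Gamma_i}\bigl[\Phi(\Gamma,z(\Gamma))\bigr]=\lvert z_i\rvert^2-\sum\nolimits_{j\ne i}\Gamma_j\log\lvert z_{ij}\rvert^2 ,
\]
and likewise for $z'$. Therefore
\[
\sum\nolimits_{j\ne i}\Gamma_j\log f_{ij}=\lvert z_i\rvert^2-\lvert z_i'\rvert^2 .
\]
Differentiating with respect to $\Gamma_k$, $k\ne i$, we get
\[
\log f_{ik}=\frac{\partial}{\partial\Gamma_k}\bigl(\lvert z_i\rvert^2-\lvert z_i'\rvert^2\bigr)-\sum_{j\ne i}\frac{\Gamma_j}{f_{ij}}\frac{\partial f_{ij}}{\partial\Gamma_k}.
\]
So both $f_{ik}$ and $\log f_{ik}$ are Nash, and $f_{ik}$ is constant by Lemma~\ref{lem:nash}. Equality of the energies now says that the polynomial $\sum_{i<j}\Gamma_i\Gamma_j\log f_{ij}$ vanishes on $U$. Its coefficients are thus zero, as required.
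\end{proof}

Together with Lemma~\ref{lem:exist}, this gives the following.

\begin{cor}[Generic uniqueness]
For almost all positive circulations, the ground state is unique up to rotation and reflection.
\end{cor}

\section{Degenerations and resonances}\label{sec:resonance}

The relation \eqref{eq:residue} has integer coefficients of unknown size. In this section we refine it into relations with coefficients $0$ and $\pm1$, indexed by pairs of partitions.

Let $\pi$ and $\sigma$ be partitions of $[n]$. We write $\hat0$ for the partition into singletons and $\hat1$ for the partition with one block. We call the blocks of $\pi$ \textit{rows}, the blocks of $\sigma$ \textit{columns}, and the nonempty intersections of a row with a column \textit{cells}. The \textit{table} of $(\pi,\sigma)$ is the matrix
\[
\Gamma^{\pi,\sigma}=[\Gamma_{A\cap B}]_{A\in\pi,\,B\in\sigma}.
\]
A pair $\{i,j\}$ is \textit{close} if $i$ and $j$ lie in the same cell, and \textit{far} if they lie in different rows and in different columns. Let $L(\pi)$ be the sum of $\Gamma_i\Gamma_j$ over the pairs contained in a block of $\pi$, and let
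\begin{align*}
R_{\pi,\sigma}&:=L(\pi)+L(\sigma)-L\\
&\phantom{:}=\sum_{\{i,j\}\text{ close}}\Gamma_i\Gamma_j-\sum_{\{i,j\}\text{ far}}\Gamma_i\Gamma_j .
\end{align*}
We call $(\hat0,\hat1)$ and $(\hat1,\hat0)$ the \textit{trivial} pairs of partitions. They are the only ones for which $R_{\pi,\sigma}$ is the zero polynomial. Indeed, if there is no far pair, then $\pi$ or $\sigma$ is $\hat1$, and if there is no close pair either, then the other one is $\hat0$.

\begin{defi}\label{def:res}
A nontrivial pair $(\pi,\sigma)$ is a \textit{resonance} of $\Gamma$ if
\begin{enumerate}[\upshape (i)]
\item $R_{\pi,\sigma}(\Gamma)=0$, and
\item there are vectors $\zeta\in\CC^\pi$ and $\theta\in\CC^\sigma$, each with pairwise distinct entries, such that $\zeta^{\mathsf T}\Gamma^{\pi,\sigma}=0$ and $\Gamma^{\pi,\sigma}\theta=0$.
\end{enumerate}
\end{defi}

For instance, $(\hat1,\hat1)$ is a resonance exactly when $L=0$.

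The next lemma is the main tool of this article. We state it for a deformation of \eqref{eq:zw} that will be needed in Section~\ref{sec:count}, namely
\begin{equation}\label{eq:kappa}
\Gamma_iw_i=\sum\nolimits_{j\ne i}\frac{\kappa_{ij}}{z_{ij}},\qquad
\Gamma_iz_i=\sum\nolimits_{j\ne i}\frac{\kappa'_{ij}}{w_{ij}},
\end{equation}
where $\kappa_{ij}=\kappa_{ji}$ and $\kappa'_{ij}=\kappa'_{ji}$. The choice $\kappa_{ij}=\kappa'_{ij}=\Gamma_i\Gamma_j$ gives back \eqref{eq:zw}.

\begin{lemma}\label{lem:scale}
Let $\Gamma\in(\CC^*)^n$, and let $\kappa_{ij},\kappa'_{ij}\in\CC[[t]]$ have constant term $\Gamma_i\Gamma_j$. Let $z,w\in\CC((t))^n$ satisfy \eqref{eq:kappa}, with all $z_{ij},w_{ij}\ne0$. For $k\in\mathbb Z$, define partitions $\pi_k,\sigma_k$ by
\begin{align*}
i,j\text{ lie in one block of }\pi_k&\iff\ord z_{ij}>k,\\
i,j\text{ lie in one block of }\sigma_k&\iff\ord w_{ij}\ge-k .
\end{align*}
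Then each $(\pi_k,\sigma_k)$ is trivial or a resonance of $\Gamma$. If all of them are trivial, then there is a $k_0$ such that $\ord z_{ij}=k_0$ and $\ord w_{ij}=-k_0$ for all $i\ne j$.
\end{lemma}

\begin{proof}
Write $z=\sum_lz^{(l)}t^l$ and $w=\sum_lw^{(l)}t^l$ with $z^{(l)},w^{(l)}\in\CC^n$. Let $A$ be a block of $\pi_k$. When we sum the first equation of \eqref{eq:kappa} over $i\in A$, the terms with $j\in A$ cancel in pairs, and so
\begin{equation}\label{eq:block}
\sum_{i\in A}\Gamma_iw_i=\sum_{i\in A,\,j\notin A}\frac{\kappa_{ij}}{z_{ij}} .
\end{equation}
Every term on the right has order at least $-k$.

We begin with condition (ii). For $l<-k$, \eqref{eq:block} gives $\sum_{i\in A}\Gamma_iw_i^{(l)}=0$ for every row $A$. By the definition of $\sigma_k$, these vectors $w^{(l)}$ are constant on each column, and any two columns are distinguished by one of them. A generic linear combination of them is the required $\theta$. In the same way, $\sum_{i\in B}\Gamma_iz_i$ has order greater than $k$ for each column $B$, and a generic linear combination of the $z^{(l)}$, $l\le k$, is the required $\zeta$.

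For condition (i), take the coefficient of $t^{-k}$ in \eqref{eq:block}:
\[
\sum_{i\in A}\Gamma_iw_i^{(-k)}=\sum_{\substack{i\in A,\,j\notin A\\ \ord z_{ij}=k}}\frac{\Gamma_i\Gamma_j}{z_i^{(k)}-z_j^{(k)}} .
\]
Multiply by the common value of $z_i^{(k)}$, $i\in A$, and sum over all rows $A$. Each pair $\{i,j\}$ with $\ord z_{ij}=k$ occurs twice on the right, and its two terms add up to $\Gamma_i\Gamma_j$. This proves the first equality in
\begin{equation}\label{eq:scale}
\sum_{\substack{i<j\\ \ord z_{ij}=k}}\!\!\Gamma_i\Gamma_j=\langle z^{(k)},w^{(-k)}\rangle=\!\!\sum_{\substack{i<j\\ \ord w_{ij}=-k}}\!\!\Gamma_i\Gamma_j ,
\end{equation}
and the second follows by exchanging the roles of $z$ and $w$. Summing \eqref{eq:scale} over all indices greater than $k$ gives $L(\pi_k)=L-L(\sigma_k)$, which is (i).

Finally, $\pi_k$ gets finer as $k$ increases, passing from $\hat1$ to $\hat0$. If all pairs are trivial, there is thus a $k_0$ such that $(\pi_k,\sigma_k)$ is $(\hat1,\hat0)$ for $k<k_0$ and $(\hat0,\hat1)$ for $k\ge k_0$. This is the last assertion.
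\end{proof}

Multiplying \eqref{eq:scale} by $k$ and summing over $k$ recovers \eqref{eq:residue}. We now combine the information from all points of a curve.

\begin{proposition}\label{prop:balance}
If $\RE(\Gamma)$ is infinite, then there is a nonempty finite list of resonances of $\Gamma$, repetitions allowed, such that each pair $\{i,j\}$ is close in exactly as many members of the list as it is far.
\end{proposition}

\begin{proof}
Let $X$ be a curve of relative equilibria. At each point of $X$, expand $z$ and $w$ in a local parameter and apply Lemma~\ref{lem:scale}. List the nontrivial pairs $(\pi_k,\sigma_k)$ over all points and all $k$. Only points where some $z_{ij}$ or $w_{ij}$ has a zero or pole contribute, and each contributes finitely often, so the list is finite. If it were empty, then since $z_{12}=1$ we would have $k_0=0$ at every point. All $z_{ij},w_{ij}$ would then be constant, which is not the case.

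The pair $\{i,j\}$ is close for $(\pi_k,\sigma_k)$ when $-\ord w_{ij}\le k<\ord z_{ij}$, and far when $\ord z_{ij}\le k<-\ord w_{ij}$. So at each point, the number of $k$ for which it is close, minus the number for which it is far, equals $\ord(z_{ij}w_{ij})$. These orders sum to zero over $X$.
\end{proof}

\begin{cor}\label{cor:poly}
Let $D(\Gamma)$ be the product of $R_{\pi,\sigma}(\Gamma)$ over all nontrivial pairs. Then $D$ is a nonzero polynomial, and $\RE(\Gamma)$ is finite whenever $D(\Gamma)\ne0$.
\end{cor}

For example, $\Gamma_i=2^{2^i}$ satisfies $D(\Gamma)\neq0$ for every $n$, since the products $\Gamma_i\Gamma_j$ are distinct powers of $2$.

\section{Finiteness of relative equilibria}\label{sec:finite}

To go beyond Corollary~\ref{cor:poly} we use condition (ii), which restricts the shape of a resonance. Let $G(\pi,\sigma)$ be the bipartite graph whose vertices are the rows and the columns and whose edges are the cells. A pair $\{i,j\}$ is far exactly when the cells of $i$ and $j$ are \textit{disjoint edges}, i.e., have no common endpoint.

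\begin{lemma}\label{lem:shape}
Let $(\pi,\sigma)$ be a resonance with at least two rows and two columns, and suppose that $\Gamma_C\ne0$ for every cell $C$. Then $G=G(\pi,\sigma)$ satisfies one of the following.
\begin{enumerate}[\upshape (a)]
\item $G$ is a cycle of length four.
\item $G$ has at least four pairs of disjoint edges, and it has two adjacent edges that are both disjoint from a third.
\end{enumerate}
In case \textup{(b)}, $G$ has at least five edges or is the union of two vertex-disjoint paths of length two.
\end{lemma}

\begin{proof}
If $G$ contains a cycle of length at least six, that cycle already has the properties in (b). Suppose that $G$ contains a cycle of length four and a further edge $e$. Then $e$ has at most one endpoint on the cycle, so it is disjoint from two adjacent edges of the cycle. The cycle supplies two more disjoint pairs, and (b) holds. In both cases there are at least five edges. As $G$ has no isolated vertices, it remains to treat the case where $G$ is a forest.

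Let $\zeta,\theta$ be as in Definition~\ref{def:res}. Each has at most one zero entry. Let $G'$ be the nonempty subforest formed by the edges at the rows $A$ with $\zeta_A\ne0$. Since $\zeta^{\mathsf T}\Gamma^{\pi,\sigma}=0$, no column has degree one in $G'$. So two of the leaves of $G'$ are rows $A_1,A_2$, and these also have degree one in $G$. Since $\Gamma^{\pi,\sigma}\theta=0$, the entry of $\theta$ at the column adjacent to $A_1$ is zero, and the same holds for $A_2$. Hence both are adjacent to the same column $B_0$, with $\theta_{B_0}=0$.

By symmetry there are two columns $B_1,B_2$, at which $\theta$ is nonzero, adjacent to a row $A_0$ with $\zeta_{A_0}=0$. The paths $A_1B_0A_2$ and $B_1A_0B_2$ are vertex-disjoint. This gives (b) and the last assertion.
\end{proof}

Consider the finite family of polynomials consisting of the $R_{\pi,\sigma}$ for nontrivial $(\pi,\sigma)$ and the $\Gamma_A$ for nonempty $A\subseteq[n]$. Let $\mathcal A_n\subset\CC^n$ be the set of points at which two coprime members of this family vanish. It is an algebraic set of codimension at least two. Our first main result extends the first half of Theorem~\ref{thm:YZ} to any number of vortices.

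\begin{theorem}\label{thm:codim}
For every $n$ and every $\Gamma\in(\CC^*)^n\setminus\mathcal A_n$, the set $\RE(\Gamma)$ is finite.
\end{theorem}

\begin{proof}
Suppose that $\RE(\Gamma)$ is infinite. Every resonance has a close pair or a far pair. So by Proposition~\ref{prop:balance}, some pair $\{i,j\}$ is close for one resonance $(\pi,\sigma)$ and far for another resonance $(\pi',\sigma')$. Let $R=R_{\pi,\sigma}$ and $R'=R_{\pi',\sigma'}$.

We claim that $R$ is irreducible. If not, it is a product of two linear forms. Since $R$ has no square terms, these involve disjoint sets of variables, indexed by $S\ni i$ and $S'\ni j$, say. The monomials of $R$ are then exactly the $\Gamma_a\Gamma_b$ with $a\in S$ and $b\in S'$. But $i$ and $j$ lie in the same cell, so for every other index $k$ the monomials $\Gamma_i\Gamma_k$ and $\Gamma_j\Gamma_k$ have the same coefficient. This forces $S=\{i\}$ and $S'=\{j\}$. Hence $R=\Gamma_i\Gamma_j$, which contradicts $R(\Gamma)=0$.

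As $\Gamma\notin\mathcal A_n$, it follows that no $\Gamma_A$ vanishes and that $R'$ is a multiple of $R$. Comparing the coefficients of $\Gamma_i\Gamma_j$ gives $R'=-R$. So the far pairs of $(\pi',\sigma')$ are the close pairs of $(\pi,\sigma)$. In particular, for $(\pi',\sigma')$ and $a\ne b$,
\begin{equation}\label{eq:trans}
\{a,c\}\text{ and }\{b,c\}\text{ far}\ \Longrightarrow\ \{a,b\}\text{ far}.
\end{equation}
Since $(\pi',\sigma')$ has a far pair, it has at least two rows and two columns, and Lemma~\ref{lem:shape} applies. Case (b) contradicts \eqref{eq:trans}. In case (a), \eqref{eq:trans} forces all four cells to be singletons, so after relabeling the table is $\bigl[\begin{smallmatrix}\Gamma_1&\Gamma_2\\ \Gamma_3&\Gamma_4\end{smallmatrix}\bigr]$. Conditions (i) and (ii) now give $\Gamma_1\Gamma_4+\Gamma_2\Gamma_3=0$ and $\Gamma_1\Gamma_4-\Gamma_2\Gamma_3=0$. This is impossible for nonzero circulations.
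\end{proof}

For positive circulations and small $n$, it is enough to count pairs.

\begin{theorem}\label{thm:six}
Let the circulations be positive. If $n\le6$, then $\RE(\Gamma)$ is finite. If $n=7$, then $\RE(\Gamma)$ is finite unless, after relabeling,
\begin{equation}\label{eq:seven}
\Gamma_5\Gamma_6=\Gamma_7\sum_{i=1}^4\Gamma_i=\frac12\sum_{1\le i<j\le4}\Gamma_i\Gamma_j .
\end{equation}
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:balance}, it suffices to show that every resonance $(\pi,\sigma)$ has more far pairs than close pairs. If $\pi=\hat1$, then (i) reads $L(\sigma)=0$, so $\sigma=\hat0$ by positivity and the pair is trivial. Hence there are at least two rows, and likewise two columns, and Lemma~\ref{lem:shape} applies. In particular there are at least four cells.

With at least $m$ cells there are at most $\binom{n-m+1}{2}$ close pairs. In case (a), if the cells have sizes $n_{11},n_{12},n_{21},n_{22}$, the number of far pairs is
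\[
n_{11}n_{22}+n_{12}n_{21}\ge n-2 .
\]
For $4\le n\le6$ this exceeds $\binom{n-3}{2}$. In case (b) there are at least four far pairs, and $4>\binom{n-3}{2}$ for $4\le n\le6$. This settles $n\le6$.

Let $n=7$. In case (b) with at least five cells, there are at most three close pairs and at least four far ones. In case (b) with four cells, there are at most six close pairs, and the two paths give at least $2\cdot5$ far ones. In case (a) there are at least five far pairs, and there are at most four close pairs unless the cells have sizes $4,1,1,1$. In that event, label the large cell $\{1,2,3,4\}$ and the opposite cell $\{7\}$. Condition (ii) gives the first equality in \eqref{eq:seven}, and (i) then gives the second.
\end{proof}

\begin{example}\label{ex:roberts}
Theorem~\ref{thm:six} fails without positivity. For $\Gamma=(1,1,1,1,-\frac12)$, the rhombi
\[
z=(a,-a,b\sqrt{-1},-b\sqrt{-1},0),\qquad a^2+b^2=2,
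\]
are relative equilibria, a continuum of the kind found by Roberts \cite{Roberts}. As $a\to0$ we obtain the resonance $(125|3|4,\hat1)$, for which $\{1,2\}$ is close. As $a\to\infty$ through complex values we obtain $(13|24|5,\,14|23|5)$, for which $\{1,2\}$ is far.

On the other hand, eight identical vortices have a resonance with table $\bigl[\begin{smallmatrix}3&3\\1&1\end{smallmatrix}\bigr]$, which has six close and six far pairs. Its images under all permutations form a list as in Proposition~\ref{prop:balance}. So that proposition alone cannot decide finiteness for all positive circulations.
\end{example}

\section{The number of complex relative equilibria}\label{sec:count}

We now count the points of $\RE(\Gamma)$ by viewing them as critical points of a product of powers. We will use the following generalization of a theorem of Orlik and Terao \cite{OT}. Here $\chi$ is the topological Euler characteristic.

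\begin{theorem}[Huh \cite{Huh}]\label{thm:huh}
Let $Y$ be a smooth irreducible closed subvariety of dimension $d$ of a torus with coordinates $f_1,\dots,f_N$. For all $u$ in a nonempty Zariski open subset of $\CC^N$, the form $\sum_au_a\,df_a/f_a$ has exactly $(-1)^d\chi(Y)$ zeros on $Y$, all of them nondegenerate.
\end{theorem}

Assume that $\Gamma_{[n]}\ne0$. Let $V=\{z\in\CC^n:\sum_i\Gamma_iz_i=0\}$, so that $\CC^n=V\oplus\CC\mathbf1$ with $\mathbf 1=(1,\dots,1)$. Let $M\subset\PP(V)$ be the complement of the hyperplanes $z_{ij}=0$, and let
\[
Y=\{([z],[w])\in M\times M:\langle z,w\rangle\ne0\}.
\]
This is a smooth irreducible variety of dimension $2n-4$. The functions $z_{ij}/z_{12}$ and $w_{ij}/w_{12}$, for $i<j$ and $(i,j)\ne(1,2)$, together with $\langle z,w\rangle/(z_{12}w_{12})$, embed it as a closed subvariety of a torus. The forms in Theorem~\ref{thm:huh} are then
\[
\alpha_{\kappa,\kappa'}=\sum_{i<j}\Bigl(\kappa_{ij}\frac{dz_{ij}}{z_{ij}}+\kappa'_{ij}\frac{dw_{ij}}{w_{ij}}\Bigr)-\ell\,\frac{d\langle z,w\rangle}{\langle z,w\rangle},
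\]
where $(\kappa,\kappa')$ ranges over the vector space $K$ defined by $\sum_{i<j}\kappa_{ij}=\sum_{i<j}\kappa'_{ij}$, and $\ell$ denotes this common sum.

Suppose that $\ell\ne0$, and choose representatives with $\langle z,w\rangle=\ell$. Then $\alpha_{\kappa,\kappa'}$ vanishes if and only if the covector with entries $\sum_{j\ne i}\kappa_{ij}/z_{ij}-\Gamma_iw_i$, and its counterpart with $z$ and $w$ exchanged, annihilate $V$. Both covectors always annihilate $\mathbf1$, so this is equivalent to \eqref{eq:kappa}.

Let $\kappa^0\in K$ be the point $\kappa_{ij}=\kappa'_{ij}=\Gamma_i\Gamma_j$. If $L\ne0$, then by \eqref{eq:basic} the zeros of $\alpha_{\kappa^0}$ are exactly the points of $\RE(\Gamma)$. The \textit{multiplicity} of an isolated complex relative equilibrium is its multiplicity as a zero of this form.

For a partition $\pi$, let $\mu(\pi)=\prod_{A\in\pi}(-1)^{\lvert A\rvert-1}(\lvert A\rvert-1)!$.

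\begin{lemma}\label{lem:euler}
If $\Gamma_{[n]}\ne0$, then
\begin{equation}\label{eq:count}
\chi(Y)=\sum\nolimits_{\pi,\sigma}\mu(\pi)\mu(\sigma)\rank\Gamma^{\pi,\sigma},
\end{equation}
where the sum is over all ordered pairs of partitions of $[n]$.
\end{lemma}

\begin{proof}
Let $V_\pi\subseteq V$ consist of the vectors that are constant on each block of $\pi$. By \eqref{eq:mobius} in the Appendix, the indicator function of $M$ is the sum over $\pi$ of $\mu(\pi)$ times the indicator function of $\PP(V_\pi)$. Since $\chi$ is additive,
\[
\chi(Y)=\sum\nolimits_{\pi,\sigma}\mu(\pi)\mu(\sigma)\chi(Y_{\pi,\sigma}),
\]
where $Y_{\pi,\sigma}$ is the subset of $\PP(V_\pi)\times\PP(V_\sigma)$ on which $\langle z,w\rangle\ne0$. Let $V_\pi'\subseteq V_\pi$ be the subspace orthogonal to $V_\sigma$. Then $Y_{\pi,\sigma}$ is a bundle of affine spaces over $\PP(V_\pi)\setminus\PP(V_\pi')$. So $\chi(Y_{\pi,\sigma})=\dim V_\pi-\dim V_\pi'$, which is the rank of the pairing on $V_\pi\times V_\sigma$.

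The table $\Gamma^{\pi,\sigma}$ is the matrix of the same pairing on $(V_\pi\oplus\CC\mathbf1)\times(V_\sigma\oplus\CC\mathbf1)$. As $\mathbf1$ is orthogonal to $V$ and $\langle\mathbf1,\mathbf1\rangle\ne0$, we get $\chi(Y_{\pi,\sigma})=\rank\Gamma^{\pi,\sigma}-1$. The constant $-1$ drops out because $\sum_\pi\mu(\pi)=0$.
\end{proof}

Theorem~\ref{thm:huh} does not apply directly, since the point $\kappa^0$ is far from generic in $K$. Lemma~\ref{lem:scale} shows that no zeros are lost on the way to it.

\begin{theorem}\label{thm:count}
Suppose that $\Gamma_{[n]}\ne0$ and that $\Gamma$ has no resonance. Then the number of complex relative equilibria, counted with multiplicity, is the right-hand side of \eqref{eq:count}.
\end{theorem}

\begin{proof}
Since $(\hat1,\hat1)$ is not a resonance, $L\ne0$. Consider the incidence variety
\[
J=\{(y,\kappa,\kappa')\in Y\times K:\alpha_{\kappa,\kappa'}(y)=0\}.
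\]
The forms $\alpha_{\kappa,\kappa'}$ span every cotangent space of $Y$, so $J$ is a vector bundle over $Y$. Thus $J$ is smooth and affine of dimension $\dim K$. Let $\bar J$ be its closure in $\PP(V)\times\PP(V)\times K$.

We claim that no point of $\bar J\setminus J$ lies over $\kappa^0$. Otherwise there is a holomorphic arc $(y(t),\kappa(t),\kappa'(t))$ that lies in $J$ for small $t\ne0$, with $(\kappa(0),\kappa'(0))=\kappa^0$ and $y(0)\notin Y$. Represent $y(t)$ by vectors $z,w$ of Laurent series with $\langle z,w\rangle=\ell(t)$. They satisfy \eqref{eq:kappa}, so the last assertion of Lemma~\ref{lem:scale} applies. Replacing $(z,w)$ by $(t^{-k_0}z,t^{k_0}w)$, we may assume that all $z_{ij}$ and $w_{ij}$ have order zero. Since $z$ and $w$ take values in $V$, they are then power series, and $\langle z(0),w(0)\rangle=L\ne0$. So $y(0)\in Y$, a contradiction.

The image of $\bar J\setminus J$ in $K$ is closed. Its complement $K^\circ$ is therefore a Zariski open neighborhood of $\kappa^0$, over which the projection $J\to K$ is proper and affine, hence finite. A finite morphism between smooth varieties of the same dimension is flat, so all fibers over $K^\circ$ have the same length. This length is $\chi(Y)$ by Theorem~\ref{thm:huh}, as $\dim Y$ is even. Lemma~\ref{lem:euler} completes the proof.
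\end{proof}

Let $\nu(\pi,\sigma)$ be the size of a maximum matching in $G(\pi,\sigma)$, and let
\[
N(n)=\sum\nolimits_{\pi,\sigma}\mu(\pi)\mu(\sigma)\,\nu(\pi,\sigma).
\]

\begin{cor}\label{cor:N}
For $\Gamma$ outside an algebraic hypersurface, there are exactly $N(n)$ complex relative equilibria, counted with multiplicity. For any $\Gamma$ with $L\Gamma_{[n]}\ne0$, the set $\RE(\Gamma)$ has at most $N(n)$ isolated points.
\end{cor}

\begin{proof}
The entries of $\Gamma^{\pi,\sigma}$ at the cells are linearly independent forms in $\Gamma$, and the other entries are zero. So its generic rank is $\nu(\pi,\sigma)$. Since $D(\Gamma)\neq0$ excludes all resonances, the first statement follows from Theorem~\ref{thm:count}.

For the second, identify $V$ with $\CC^n/\CC\mathbf1$, on which
\[
\langle z,w\rangle=\Gamma_{[n]}^{-1}\sum\nolimits_{i<j}\Gamma_i\Gamma_jz_{ij}w_{ij}.
\]
Then $M$ does not depend on $\Gamma$, and $\alpha_{\kappa^0}$ depends holomorphically on $\Gamma$. Isolated zeros of a holomorphic $1$-form persist under small perturbations, so the generic count bounds their number.
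\end{proof}

\begin{example}
If $\nu(\pi,\sigma)$ is replaced by its upper bound $\min(\lvert\pi\rvert,\lvert\sigma\rvert)$, the sum defining $N(n)$ becomes the sum of the squares of the coefficients of $\prod_{j=2}^{n-1}(1+jx)$. For $n=3$ the two sums agree. For $n=4$ the upper bound fails to be attained only at $(12|3|4,\,1|2|34)$ and its relabelings, six pairs in all. Evaluating the corrections for $n=5,6$ as well gives
\begin{align*}
N(3)&=5, & N(5)&=1334-230=1104,\\
N(4)&=62-6=56, & N(6)&=43354-9970=33384 .
\end{align*}
The first value counts the three collinear and two equilateral solutions, and the second agrees with O'Neil's bound \cite{ON07}.

The ranks in \eqref{eq:count} matter for special circulations. Four identical vortices have no resonance, because (i) would equate the numbers of close and far pairs, contrary to the proof of Theorem~\ref{thm:six}. The six tables $\bigl[\begin{smallmatrix}1&1\\1&1\end{smallmatrix}\bigr]$ each lose one in rank, so the count drops from $56$ to $50$.
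\end{example}

Combining Theorem~\ref{thm:six} and Corollary~\ref{cor:N}, we obtain a bound with no genericity assumption.

\begin{cor}
Six vortices with arbitrary positive circulations have at most $33384$ relative equilibria up to translation, rotation, and dilation.
\end{cor}

\appendix

We collect here the background used in Sections~\ref{sec:unique} and~\ref{sec:count}.

A \textit{Nash function} on an open semialgebraic subset of $\RR^n$ is a real analytic function with semialgebraic graph. Nash functions are closed under arithmetic operations, partial derivatives, composition, and local inversion \cite{BCR}. Let $S\subseteq U_0\times\RR^m$ be semialgebraic, with $U_0\subseteq\RR^n$ open and semialgebraic, and suppose that almost all fibers of $S$ over $U_0$ are finite. By cylindrical decomposition into Nash cells \cite{BCR}, there are finitely many disjoint connected open semialgebraic sets, covering $U_0$ up to a null set, over each of which $S$ is a finite union of graphs of Nash maps.

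\begin{lemma}\label{lem:nash}
If $f>0$ and $\log f$ are both Nash on a connected open set, then $f$ is constant.
\end{lemma}

\begin{proof}
Otherwise $g=\log f$ has nonvanishing derivative along some line segment. On that segment $g$ has a Nash inverse, so $\exp=f\circ g^{-1}$ is Nash on an interval. But the exponential function is transcendental.
\end{proof}

The number $\mu(\pi)$ of Section~\ref{sec:count} is the value $\mu(\hat0,\pi)$ of the M\"obius function of the partition lattice \cite{Stanley}. For every partition $\tau$, it satisfies
\begin{equation}\label{eq:mobius}
\sum_{\pi\text{ refines }\tau}\mu(\pi)=\begin{cases}1&\text{if }\tau=\hat0,\\0&\text{otherwise.}\end{cases}
\end{equation}
In Lemma~\ref{lem:euler} we apply this to the partition $\tau$ that records which coordinates of $z$ coincide, and to $\tau=\hat1$.

\begin{thebibliography}{99}

\bibitem{AK} A.~Albouy and V.~Kaloshin, ``Finiteness of central configurations of five bodies in the plane,'' \textit{Ann. of Math.}, vol.~176, pp.~535--588, 2012.

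\bibitem{Aref} H.~Aref, P.~K. Newton, M.~A. Stremler, T.~Tokieda, and D.~L. Vainchtein, ``Vortex crystals,'' \textit{Adv. Appl. Mech.}, vol.~39, pp.~1--79, 2003.

\bibitem{BCR} J.~Bochnak, M.~Coste, and M.-F. Roy, \textit{Real Algebraic Geometry}. Springer, 1998.

\bibitem{CT} Z.~Chen and Z.~Tong, ``Finiteness of planar central configurations of five bodies for all positive masses: On Smale's sixth problem,'' arXiv:2610.16107, 2026.

\bibitem{DP} T.~Dias and B.-Y. Pan, ``Generic finiteness for a class of symmetric planar central configurations of the six-body problem and the six-vortex problem,'' arXiv:1811.08681, 2018.

\bibitem{FO} S.~Friedland and G.~Ottaviani, ``The number of singular vector tuples and uniqueness of best rank-one approximation of tensors,'' \textit{Found. Comput. Math.}, vol.~14, pp.~1209--1242, 2014.

\bibitem{HM06} M.~Hampton and R.~Moeckel, ``Finiteness of relative equilibria of the four-body problem,'' \textit{Invent. Math.}, vol.~163, pp.~289--312, 2006.

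\bibitem{HM09} M.~Hampton and R.~Moeckel, ``Finiteness of stationary configurations of the four-vortex problem,'' \textit{Trans. Amer. Math. Soc.}, vol.~361, pp.~1317--1332, 2009.

\bibitem{Huh} J.~Huh, ``The maximum likelihood degree of a very affine variety,'' \textit{Compos. Math.}, vol.~149, pp.~1245--1266, 2013.

\bibitem{JL} A.~N. Jensen and A.~Leykin, ``Smale's 6th problem for generic masses,'' arXiv:2301.02305, 2023.

\bibitem{LL} K.~Liu and Y.~Liu, ``Finiteness of planar central configurations of five bodies with positive masses,'' arXiv:2610.28168, 2026.

\bibitem{Newton} P.~K. Newton, \textit{The $N$-Vortex Problem: Analytical Techniques}. Springer, 2001.

\bibitem{ON87} K.~A. O'Neil, ``Stationary configurations of point vortices,'' \textit{Trans. Amer. Math. Soc.}, vol.~302, pp.~383--425, 1987.

\bibitem{ON07} K.~A. O'Neil, ``Relative equilibrium and collapse configurations of four point vortices,'' \textit{Regul. Chaotic Dyn.}, vol.~12, pp.~117--126, 2007.

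\bibitem{OT} P.~Orlik and H.~Terao, ``The number of critical points of a product of powers of linear functions,'' \textit{Invent. Math.}, vol.~120, pp.~1--14, 1995.

\bibitem{QCL} Y.~Qi, P.~Comon, and L.-H. Lim, ``Uniqueness of nonnegative tensor approximations,'' \textit{IEEE Trans. Inform. Theory}, vol.~62, pp.~2170--2183, 2016.

\bibitem{Roberts} G.~E. Roberts, ``A continuum of relative equilibria in the five-body problem,'' \textit{Phys. D}, vol.~127, pp.~141--145, 1999.

\bibitem{Smale} S.~Smale, ``Mathematical problems for the next century,'' \textit{Math. Intelligencer}, vol.~20, no.~2, pp.~7--15, 1998.

\bibitem{Stanley} R.~P. Stanley, \textit{Enumerative Combinatorics}, vol.~1, 2nd ed. Cambridge University Press, 2012.

\bibitem{Tomar} T.~S. Tomar, ``Smale's sixth problem for five bodies in the plane, with a proof formalized in Lean,'' arXiv:2610.13100, 2026.

\bibitem{Yu} X.~Yu, ``Finiteness of stationary configurations of the planar four-vortex problem,'' \textit{Adv. Math.}, vol.~435, 2023.

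\bibitem{YZ} X.~Yu and S.~Zhu, ``On finiteness of stationary configurations of the planar five-vortex problem,'' arXiv preprint.

\end{thebibliography}

\end{document}
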